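\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\mc}{\mathcal}
\newcommand{\mb}{\mathbb}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Ell}{\operatorname{Ell}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[$C^*$-algebras of hyperbolic groups and graph products]{Classifying $C^*$-algebras of hyperbolic groups and graph products by their von Neumann algebras and $K$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that two icc hyperbolic groups with the Haagerup property have isomorphic reduced $C^*$-algebras exactly when they have isomorphic von Neumann algebras and the same $K$-theory, with its unit and trace. This covers the icc hyperbolic graph products of finite groups. The result follows from a classification, up to unitary conjugacy, of weakly dense $C^*$-subalgebras of an arbitrary $\mathrm{II}_1$ factor. There nuclearity is replaced by a weaker property, nuclearity at infinity, which we establish for every hyperbolic group. Two further consequences follow. Up to an inner automorphism, every automorphism of $L(\mb F_n)$ restricts to an automorphism of $C^*_r(\mb F_n)$. Every tempered representation of a hyperbolic group that is disjoint from the regular representation generates an injective von Neumann algebra.
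\end{abstract}
\maketitle

\section{Introduction}

A graph product is assembled from groups or algebras placed at the vertices of a graph, with the edges recording which of them commute. Its reduced form comes with two operator algebras, a $C^*$-algebra and a von Neumann algebra. One would like to know what each of them remembers. This paper determines how much more the first remembers than the second, for hyperbolic graph products of finite groups and for many other hyperbolic groups.

Graph products of groups go back to Green \cite{green}, and Meier \cite{meier} decided when they are hyperbolic. Caspers--Fima \cite{CF} developed their operator algebras. Atkinson \cite{atkinson}, extending Boca \cite{boca}, constructed graph products of completely positive maps. Such maps are the basic tool for approximation properties. The strongest of these, nuclearity, leads to classification by $K$-theory and traces; see \cite{CGSTW} and its references. However, it fails for the reduced $C^*$-algebra of every non-amenable group.

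Classification has recently moved past nuclearity for free products. Hirshberg--Phillips \cite{HP} proved an isomorphism theorem for infinite reduced free products. Elliott--Li--Niu \cite{ELN} classified reduced free products of nuclear UCT algebras after a fixed free factor is adjoined. Curda--Hua--Slutsky \cite{CHS} showed that $\mb F_\infty$ is not $C^*$-superrigid. After the solution of the free group factor problem \cite{openai}, Shlyakhtenko \cite{shl} proved that the $C^*$-algebras of free semicircular systems with at least two elements are all isomorphic. Each of these results depends on a free product decomposition.

Our purpose is to prove a classification theorem with abstract hypotheses, in which the von Neumann algebra is arbitrary and is part of the invariant. We call an exact, weakly dense $C^*$-subalgebra $A$ of a $\mathrm{II}_1$ factor $M$ \emph{nuclear at infinity} if, roughly, its compressions to corners of small trace are nearly nuclear maps (Definition \ref{nai}). The main result, Theorem \ref{main}, says the following.
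\begin{quote}
\emph{Two weakly dense separable unital $C^*$-subalgebras of $M$ that are nuclear at infinity, have strict comparison and satisfy the UCT are unitarily conjugate in $M$ if and only if they have the same Elliott invariant.}
\end{quote}
Theorem \ref{hyp} supplies the examples: \emph{$C^*_r(G)\subset L(G)$ is nuclear at infinity for every hyperbolic group $G$.}

Theorem \ref{hyp} is proved in \S\ref{sec:corners}. It is in the spirit of the Akemann--Ostrand property \cite{AO,solid}. That property concerns right multiplication by fixed group elements, whereas we must allow arbitrary coefficients that vary with the corner. We combine a Cotlar identity of the kind found by Mei--Ricard \cite{MR} (see also \cite{GPX}) with the block norms of Buchholz \cite{buch}, and obtain a recursion on word length. The classification, in \S\ref{sec:class}, follows Schafhauser's method of lifting along the trace-kernel extension \cite{schaf1,schaf2}, as developed in \cite{CGSTW,HW}. The new points are the construction of weakly nuclear lifts of a map that is not itself nuclear, and the control of the implementing unitaries in $M$.

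The consequences are collected in \S\ref{sec:cons}. For icc hyperbolic groups with the Haagerup property, the $C^*$-isomorphism problem reduces to the von Neumann one and a $K$-theory computation (Corollary \ref{groups}). For right-angled Coxeter groups the computation amounts to counting cliques (Corollary \ref{racg}). Automorphisms of the group factor descend to the $C^*$-algebra (Corollary \ref{aut}). Finally, the regular representation is the only source of non-injectivity among tempered representations (Corollary \ref{tempered}). We do not classify the factors themselves. The Haagerup property is used only to obtain the UCT.

\section{Preliminaries}

\subsection{Hyperbolic groups}\label{sub:hyp}

Let $G$ be a hyperbolic group with an ordered finite symmetric generating set $S$. Write $S_R$ for the sphere of radius $R$, and put $\lambda=|S|+1$. A ball of radius $R$ has at most $\lambda^R$ elements. The Gromov product $(a|b)=\frac12(|a|+|b|-|a^{-1}b|)$ satisfies
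\begin{equation}\label{gromov}
(a|c)\geq\min\{(a|b),(b|c)\}-\delta_0,\qquad (a|h)+(h^{-1}a|h^{-1})=|h|,
\end{equation}
for a fixed integer $\delta_0\geq0$. We use three classical facts.

\begin{enumerate}
\item[(H1)] There are $\eps_0>0$ and a metric $\varrho$ on $G$ with $\frac14e^{-\eps_0(a|b)}\leq\varrho(a,b)\leq e^{-\eps_0(a|b)}$ for $a\neq b$. This is the chain construction of a visual metric, applied on $G$ itself; see \cite[Chapter 7]{GH}.
\item[(H2)] For $c$ supported on $S_n$, convolution by $c$ on $\ell^2(G)$ has norm at most $P(n)\|c\|_2$, where $P$ is a fixed polynomial \cite{harpe}.
\item[(H3)] The shortlex geodesic words are accepted by a finite deterministic automaton \cite{epstein}. We call these words \emph{normal} and identify them with the elements of $G$. Subwords of normal words are normal.
\end{enumerate}

\subsection{Nuclearity at infinity}

Put $\mc C=C^*(\mb F_\infty)$, and let $\odot$ denote the algebraic tensor product. For a map $\Phi$ and a tensor $z$ we abbreviate $(\Phi\otimes\id_{\mc C})(z)$ to $\Phi(z)$, and $(b\otimes1)z$ to $bz$. For a $C^*$-algebra $D$ put $D_\infty=\ell^\infty(D)/c_0(D)$. The following facts are standard.

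\begin{enumerate}
\item[(T1)] If $A$ is unital and exact, a cp map $\Phi:A\to D$ is nuclear if and only if $\Phi\otimes\id$ is bounded from $A\otimes_{\min}\mc C$ to $D\otimes_{\max}\mc C$. Indeed, boundedness yields a cp extension $B(H)\to D^{**}$, and the inclusion $A\subset B(H)$ is nuclear; see \cite[\S\S3.6, 3.8, 3.9]{BO}.
\item[(T2)] For a von Neumann algebra $M$, the norm of $M\otimes_{\max}\mc C$ is computed by the representations that are normal on $M$ \cite{kirch,pisbook}.
\item[(T3)] The maximal norm of an element of $D_\infty\odot\mc C$ is the $\limsup$ of the maximal norms of a representing sequence in $\ell^\infty(D)\odot\mc C$. This follows from the lifting property of $\mc C$ \cite{pisLP}.
\item[(T4)] Exact $C^*$-algebras are locally reflexive \cite[Chapter 9]{BO}.
\item[(T5)] (Haagerup) If $A\subset M$ and the canonical map $A\to A^{**}$ has a completely bounded extension to $M$, then it has a contractive cp extension \cite[Chapter 23]{pisbook}. In this case $A\otimes_{\max}\mc C\to M\otimes_{\max}\mc C$ is isometric.
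\end{enumerate}

\begin{dfn}\label{nai}
Let $M$ be a von Neumann algebra with a faithful normal tracial state $\tau$. A weakly dense separable unital $C^*$-subalgebra $A\subset M$ is \emph{nuclear at infinity} if the following hold.
\begin{enumerate}
\item[(N1)] $A$ is exact.
\item[(N2)] $A\otimes_{\max}\mc C\to M\otimes_{\max}\mc C$ is isometric.
\item[(N3)] For every $z\in A\odot\mc C$ and $\eps>0$ there is $\delta>0$ such that
\[\|b^*zb\|_{M\otimes_{\max}\mc C}\leq\|z\|_{\min}+\eps\]
for all contractions $b\in M$ with $\|b\|_2\leq\delta$.
\end{enumerate}
\end{dfn}

We say that $A$ has \emph{strict comparison} if $a$ is Cuntz subequivalent to $b$ whenever $a,b\in A_+$ and $d_\tau(a)<d_\tau(b)$. Here $d_\tau(a)$ is the trace of the support of $a$. The \emph{Elliott invariant} is
\[\Ell(A)=\big(K_0(A),\,[1],\,\tau_*:K_0(A)\to\mb R,\,K_1(A)\big).\]

\subsection{Absorption and $KK$-theory}

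Two $*$-homomorphisms $\varphi,\psi:A\to E$ that agree modulo an ideal $I$ form a \emph{Cuntz pair}. For separable algebras the pair has a class $[\varphi,\psi]\in KK(A,I)$. This class is additive, it is natural in $A$ and in $(E,I)$, and its image in $KK(A,E)$ is $[\varphi]-[\psi]$. We write Kasparov products as compositions.

Let $I$ be separable and stable, and let $H$ be $I$ as a Hilbert module over itself. Thus $\mc L(H)=\mc M(I)$, $\mc K(H)=I$ and $H^\infty\cong H$. A cp map $\Phi:A\to\mc L(H)$ is \emph{weakly nuclear} if $b^*\Phi(\cdot)b:A\to I$ is nuclear for every $b\in I$. We write $\Phi\equiv\Psi$ if $\Phi-\Psi$ takes compact values. Let $A$ be separable and unital.

\begin{enumerate}
\item[(K1)] Suppose $A$ satisfies the UCT. Then $KK(A,\cdot)$ agrees with nuclear $KK$-theory \cite{skand} and with $E$-theory \cite[\S25]{black}. Hence it has natural six-term exact sequences for all extensions of separable algebras, and each element of $KK(A,I)$ is the class of a Cuntz pair of weakly nuclear representations. Moreover, suppose an extension of $A$ by $I$ has a weakly nuclear cp splitting $\Phi$ and has class $0$ in $KK^1(A,I)$. Then $\Phi\oplus\sigma\equiv\rho$ for some weakly nuclear representations $\sigma$ and $\rho$; see \cite{KN,schaf1}.
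\item[(K2)] (Dadarlat--Eilers \cite[\S3]{DE}) Let $(\varphi,\psi)$ be a Cuntz pair of weakly nuclear representations with class $0$ in nuclear $KK$-theory. Then there are a weakly nuclear representation $\sigma$ and unitaries $u_n\in1+\mc K(H\oplus H)$ with $\Ad u_n\circ(\varphi\oplus\sigma)\to\psi\oplus\sigma$ pointwise in norm.
\item[(K3)] (Elliott--Kucerovsky \cite{EK}) Let $0\to I\to E\to A\to0$ be a unital extension such that $\overline{xIx}$ is stable and full in $I$ for all $x\in E_+\setminus I$. Let $\Phi:A\to\mc L(H)$ lift its Busby map. Then for every unital weakly nuclear representation $\sigma$ there is a unitary $U$ with $U(\Phi\oplus\sigma)U^*\equiv\Phi$.
\end{enumerate}

\section{Small corners of hyperbolic group algebras}\label{sec:corners}

This section is devoted to the following theorem.

\begin{thm}\label{hyp}
If $G$ is a subgroup of a hyperbolic group, then $C^*_r(G)\subset L(G)$ is nuclear at infinity.
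\end{thm}

Until \S\ref{sub:proofhyp} we assume that $G$ is itself hyperbolic and that $M=L(G)$ is a $\mathrm{II}_1$ factor. We write $L^p$ for $L^p(M,\tau)$, and $x=\sum_a\hat x(a)a$ for the Fourier series of $x\in L^2$.

\subsection{Boundary multipliers}

For bounded $f:G\to\mb R$, define $T_f$ on $L^2$ by $\widehat{T_fx}=f\hat x$.

\begin{lem}\label{cotlar}
If $f$ is $\varrho$-Lipschitz, there is a constant $C_f$ such that
\[\|T_fx\|_4\leq(1+\sqrt2)\|f\|_\infty\|x\|_4+C_f\|x\|_2\qquad(x\in L^4).\]
\end{lem}

\begin{proof}
We may assume that $\|f\|_\infty=1$ and $x\in\mb C[G]$. Put $T=T_f$, and let $T'$ be the multiplier with symbol $h\mapsto f(h^{-1})$. For $h=aa'^{-1}$ we have
\[f(a)f(a')=f(h)f(a')+f(a)f(h^{-1})-f(h)f(h^{-1})+r(a,a'),\]
where $r(a,a')=(f(a)-f(h))(f(a')-f(h^{-1}))$. By (H1) and \eqref{gromov}, $|r(a,a')|\leq Ce^{-\eps_0|h|}$ with $C$ depending on $f$. Therefore
\[Tx(Tx)^*=T\big(x(Tx)^*\big)+T'\big((Tx)x^*\big)-TT'(xx^*)+y,\]
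where $|\hat y(h)|\leq Ce^{-\eps_0|h|}\sum_a|\hat x(a)||\hat x(h^{-1}a)|$. By (H2) and duality, the last sum has $\ell^2(S_n)$-norm at most $P(n)\|x\|_2^2$ as a function of $h$. So $\|y\|_2\leq C_f^2\|x\|_2^2$ for some $C_f$. Taking $L^2$-norms gives
\[\|Tx\|_4^2\leq2\|x\|_4\|Tx\|_4+\|x\|_4^2+C_f^2\|x\|_2^2,\]
and we solve this quadratic inequality.
\end{proof}

For $s\in S_k$ put $O_s=\{b:(b|s)\geq k-\delta_0\}$ and
\[\psi_s(a)=\max\{0,\,1-4e^{\eps_0k}\varrho(a,O_s)\}.\]
These functions are Lipschitz and take values in $[0,1]$. We need two more properties.

First, suppose $\psi_s(a)>0$. Then $a\in O_s$, or $(a|b)>k$ for some $b\in O_s$. In both cases $(a|s)\geq k-2\delta_0$. Any two such $s\in S_k$ are at distance at most $6\delta_0$, so
\begin{equation}\label{overlap}
\sum_{s\in S_k}\psi_s\leq C_0:=\lambda^{6\delta_0}\qquad\text{for every }k.
\end{equation}
Second, if $s\in S_k$ lies on a geodesic from the identity to $w$, then $(w|s)=k$. Hence
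\begin{equation}\label{far}
\psi_s(a)\neq1\ \Longrightarrow\ (a|w)<k.
\end{equation}

\subsection{Products with little cancellation}

\begin{lem}\label{short}
Let $k\leq R$, $W\subset S_R$ and $X,Y\in L^4$. Suppose that $(a|w^{-1})<k$ and $(b|w)<k$ whenever $w\in W$, $\hat X(a)\neq0$ and $\hat Y(b)\neq0$. Then
\[\sum_{w\in W}\|Y^*wX\|_2^2\leq2\lambda^{2k+6\delta_0}\|X\|_4^2\|Y\|_4^2+C_R\|X\|_2^2\|Y\|_2^2,\]
where $C_R$ depends only on $R$ and $(G,S)$.
\end{lem}

\begin{proof}
Let $\xi$ and $\eta$ be the Fourier coefficients of $XX^*$ and $YY^*$. Then
\[\|Y^*wX\|_2^2=\tau(YY^*wXX^*w^{-1})=\sum_h\xi(h)\overline{\eta(whw^{-1})}.\]
Put $L=3R+2\delta_0$. Since $|\xi|\leq\|X\|_2^2$ and $|\eta|\leq\|Y\|_2^2$, the terms with $|h|<L+2R$ account for the second summand of the bound. In the remaining terms, both $h$ and $h'=whw^{-1}$ have length at least $L$.

For $g\in G$ put
\[\mc W(g)=\big\{w\in S_R:\max\{(g|w),(g^{-1}|w)\}\geq R-k-2\delta_0\big\}.\]
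By \eqref{gromov}, $\mc W(g)$ is a union of two sets of diameter at most $2k+6\delta_0$. So $|\mc W(g)|\leq2\lambda^{2k+6\delta_0}$.

We claim that $\xi(h)\neq0$ implies $w\in\mc W(h')$. Write $h=aa'^{-1}$ with $a,a'$ in the support of $\hat X$. Then $(a|h)+(a'|h^{-1})=|h|\geq2(k+\delta_0)$. After replacing $h$ by $h^{-1}$ if necessary, we have $(a|h)\geq k+\delta_0$. As $(a|w^{-1})<k$, it follows that $(h|w^{-1})<k+\delta_0$, that is, $(wh|w)>R-k-\delta_0$. Also $(h'|wh)\geq|wh|-R\geq R$. Hence $(h'|w)\geq R-k-2\delta_0$, as claimed.

By symmetry, $\eta(h')\neq0$ implies $w^{-1}\in\mc W(h)$. So each $h$, and each $h'$, occurs in at most $2\lambda^{2k+6\delta_0}$ of the remaining nonzero terms. The Cauchy--Schwarz inequality finishes the proof, because $\|\xi\|_2=\|X\|_4^2$ and $\|\eta\|_2=\|Y\|_4^2$.
\end{proof}

\subsection{A recursion on word length}

Let $z=(z_w)_{w\in S_R}$ be a family in $M$. For normal words $u,v$ of total length $R$, put $z[u,v]=z_{uv}$ if their concatenation is normal, and $z[u,v]=0$ otherwise. Define $z[s,m,t]$ likewise. Set
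\[N(z)=\max_{0\leq j\leq R}\Big\|\big(z[u,v]\big)_{v\in S_{R-j},\,u\in S_j}\Big\|,\]
where the rows of the matrix are indexed by $v$. Define
\[\beta(R,\delta)=\sup\Big|\sum_{w\in S_R}\tau(y^*wxz_w)\Big|,\qquad\beta(R)=\lim_{\delta\to0}\beta(R,\delta).\]
The supremum is over all $z$ with $N(z)\leq1$, and all $x,y$ in the unit ball of $L^2$ whose supports have trace at most $\delta$. Clearly $\beta(R)\leq|S_R|$. Put $\beta^*(R)=\max_{r\leq R}\beta(r)$.

\begin{prop}\label{subexp}
We have $\limsup_{R\to\infty}\beta^*(R)^{1/R}\leq1$.
\end{prop}

\begin{proof}
Fix $k\geq1$ and $R\geq2k$, and let $x,y,z$ be as above. In the estimates that follow, $o(1)$ tends to $0$ with $\delta$, uniformly in $x,y,z$.

\emph{Passing to $L^4$.} Put $d=(x^*x+y^*y)^{1/4}$. Its support has trace at most $2\delta$, and $\|d\|_4^4\leq2$. There are contractions $c,c'\in M$ with $x=cd^2$ and $y=c'd^2$. Put $x_0=cd$ and $y_0=c'd$. Then
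\[\|x_0\|_4,\|y_0\|_4\leq2^{1/4},\qquad\|x_0\|_2,\|y_0\|_2\leq(4\delta)^{1/4}.\]
For $s,t\in S_k$ put $y_s=T_{\psi_s}y_0$ and $x_t=T_{\psi_{t^{-1}}}x_0$. Apply Lemma \ref{cotlar} to the finitely many functions $\sum_s\pm\psi_s$, use \eqref{overlap}, and average over the signs. With $K=5C_0$, this gives
\begin{equation}\label{square}
\sum_s\|y_sd\|_2^2\leq K^2,\qquad\sum_t\|x_td\|_2^2\leq K^2
\end{equation}
for small $\delta$. The same lemma gives $\|x_0-x_t\|_4\leq3$ and $\|y_0-y_s\|_4\leq3$ for small $\delta$.

For $a,b\in L^4$ write $\langle a,b\rangle_w=\tau(b^*wa\,dz_wd)$. Let $s$ and $t$ be the prefix and the suffix of length $k$ of the normal word $w$. Then
\begin{equation}\label{four}
\tau(y^*wxz_w)=\langle x_0,y_s\rangle_w+\langle x_t,y_0\rangle_w-\langle x_t,y_s\rangle_w+\langle x_0-x_t,y_0-y_s\rangle_w.
\end{equation}
We sum each term over $w\in S_R$.

\emph{The first three terms.} Consider the rows $X=(tx_td)_{t\in S_k}$ and $Y=(s^{-1}y_sd)_{s\in S_k}$. For $m\in S_{R-2k}$ let $Z_m$ be the matrix $(z[s,m,t])_{t,s}$. Then
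\[\sum_w\langle x_t,y_s\rangle_w=\sum_{m}(\operatorname{Tr}\otimes\tau)(Y^*mXZ_m).\]
The right supports of $X$ and $Y$ have trace at most $2|S_k|\delta$, which is less than $1$ for small $\delta$. Since $M$ is a factor, we can write $X=X'v$ and $Y=Y'v'$. Here $v,v'$ are rows over $M$ that are partial isometries, and $X',Y'\in L^2$ have the same $2$-norms and support traces as $X,Y$. The sum becomes
\[\sum_m\tau(Y'^*mX'z'_m),\qquad z'_m=vZ_mv'^*.\]
The $j$th matrix in the definition of $N(z')$ is a compression of the $(k+j)$th matrix for $z$, padded with zeros. Hence $N(z')\leq1$. By \eqref{square}, the sum has modulus at most $K^2\beta(R-2k,2|S_k|\delta)$.

For the first two terms we regroup in the same way on one side only. Each of these sums has modulus at most $K\beta(R-k,2|S_k|\delta)$.

\emph{The last term.} The cases $j=0$ and $j=R$ of $N(z)\leq1$ give $\sum z_w^*z_w\leq1$ and $\sum z_wz_w^*\leq1$. Therefore
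\[\sum_w\|dz_wd\|_2^2\leq\sum_w\|z_wd^2\|_2\|d^2z_w\|_2\leq\|d\|_4^4\leq2.\]
Fix $s$ and $t$. By \eqref{far}, Lemma \ref{short} applies to $x_0-x_t$, $y_0-y_s$ and the set of words with prefix $s$ and suffix $t$. Summing over $s$ and $t$ gives
\[\sum_w\|(y_0-y_s)^*w(x_0-x_t)\|_2^2\leq162\,\lambda^{4k+6\delta_0}+o(1).\]
By Cauchy--Schwarz, the last term of \eqref{four} contributes at most $18\lambda^{2k+3\delta_0}+o(1)$.

\emph{Conclusion.} Let $\delta\to0$, and use $\beta(r)\leq\lambda^{2k}$ for $r<2k$. We obtain
\[\beta^*(R)\leq3K^2\beta^*(R-k)+18\lambda^{2k+3\delta_0}\qquad(R\geq k).\]
Hence $\limsup_R\beta^*(R)^{1/R}\leq(3K^2)^{1/k}$. The constant $K$ does not depend on $k$, so we may let $k\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{hyp}}\label{sub:proofhyp}

Hyperbolic groups are exact \cite[\S5.3]{BO} and weakly amenable \cite{ozawa}, and both properties pass to subgroups. This gives (N1). Weak amenability provides finitely supported multipliers that tend to $1$ pointwise and have uniformly bounded cb norms. They map $L(G)$ into $C^*_r(G)$. A cluster point is a completely bounded map $L(G)\to C^*_r(G)^{**}$ as in (T5), which gives (N2).

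Property (N3) passes to subgroups, because there is a conditional expectation onto the von Neumann algebra of a subgroup. Replacing the ambient hyperbolic group by its free product with $\mb F_2$, we may assume that $G$ is hyperbolic and $M=L(G)$ is a $\mathrm{II}_1$ factor. For $z=\sum_gg\otimes c_g\in\mb C[G]\odot\mc C$ put
\[\|z\|_{\rm s}=\lim_{\delta\to0}\ \sup\big\{\|pzp'\|_{M\otimes_{\max}\mc C}:p,p'\in M\text{ projections of trace at most }\delta\big\}.\]
Let $n_0$ be the number of states of the automaton in (H3). We claim that if $z$ is supported in the ball of radius $R$, then
\begin{equation}\label{poly}
\|z\|_{\rm s}\leq n_0(R+1)\beta^*(R)\|z\|_{\min}.
\end{equation}

By (T2) it suffices to estimate $\langle z\xi,\eta\rangle$ in a representation that is normal on $M$, for unit vectors $\xi=p'\xi$ and $\eta=p\eta$. There are positive unit vectors $x,y\in L^2$, with supports under $p'$ and $p$, and left $M$-linear partial isometries $V,V'$ defined on $L^2$, such that $Vx=\xi$ and $V'y=\eta$. The operator $V'^*c_gV$ commutes with $M$, so it is right multiplication by some $z_g\in M$. Thus
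\[\langle z\xi,\eta\rangle=\sum_{r\leq R}\sum_{w\in S_r}\tau(y^*wxz_w).\]

Fix $j\leq r$. The matrix $(c_{uv})_{u\in S_j,\,v\in S_{r-j}}$, where $uv$ is the group product, is a compression of $z$ acting on $\ell^2(G)$. So its norm is at most $\|z\|_{\min}$. The concatenation of $u$ and $v$ is normal exactly when $v$ is accepted from the state reached by $u$. Hence deleting the entries at the other positions leaves a sum of at most $n_0$ submatrices. Now compress by $V$ and $V'$. The resulting matrix of right multiplications is right multiplication by the transposed matrix over $M$. It follows that $N((z_w)_{w\in S_r})\leq n_0\|z\|_{\min}$, which proves \eqref{poly}.

We remove the constant in \eqref{poly} by taking powers, as in \cite{CHH}. Since $\|pzp'\|^2\leq\|p'z^*zp'\|$, we have $\|z\|_{\rm s}^2\leq\|z^*z\|_{\rm s}$. Iterating gives, for $m$ a power of $2$,
\[\|z\|_{\rm s}^{2m}\leq\|(z^*z)^m\|_{\rm s}\leq n_0(2mR+1)\beta^*(2mR)\|z\|_{\min}^{2m}.\]
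Proposition \ref{subexp} now yields $\|z\|_{\rm s}\leq\|z\|_{\min}$.

Finally, for a contraction $b\in M$ and $\eps>0$ there is a projection $p$ with $\|b-pb\|\leq\eps$ and $\tau(p)\leq\|b\|_2^2/\eps^2$. So (N3) holds on $\mb C[G]\odot\mc C$. It extends to $C^*_r(G)\odot\mc C$ by approximating the left legs in norm. \qed

\section{Conjugacy of dense subalgebras}\label{sec:class}

Fix a $\mathrm{II}_1$ factor $M$ with trace $\tau$. Call a weakly dense separable unital $C^*$-subalgebra of $M$ \emph{admissible} if it is nuclear at infinity, has strict comparison and satisfies the UCT.

\begin{thm}\label{main}
Let $A,B\subset M$ be admissible, let $\alpha:\Ell(A)\to\Ell(B)$ be an isomorphism, and let $\eps>0$. Then there is a unitary $u\in M$ with $\|u-1\|_2<\eps$ such that $uAu^*=B$ and $\Ad u:A\to B$ induces $\alpha$.
\end{thm}

Throughout this section $A$ and $B$ are admissible.

\subsection{Tame lifts}

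Let $\mc E_B\subset B_\infty$ consist of the classes of sequences that converge in $\|\cdot\|_2$. Taking the limit gives an extension
\[0\to J_B\to\mc E_B\xrightarrow{\ q\ }M\to0,\]
where $q$ is onto by Kaplansky's theorem. The ideal $J_B$ is also an ideal of $B_\infty$. Define $\mc E_M\supset J_M$ in the same way, and let $\iota:M\to\mc E_M$ be given by constant sequences.

A \emph{lift of $A$} is a ucp map $\Phi:A\to\mc E_M$ with $q\Phi(a)=a$ for all $a\in A$. We call it \emph{tame} if $b^*\Phi(\cdot)b:A\to M_\infty$ is nuclear for every $b\in J_M$. By (N3), (T1) and (T3), the lift $\iota|_A$ is tame.

A strictly increasing map $r:\mb N\to\mb N$ induces an endomorphism $(x_k)\mapsto(x_{r(k)})$ of $M_\infty$, which we also denote by $r$. It preserves $\mc E_B$ and satisfies $qr=q$ and $r\iota=\iota$. It maps $J_M$ onto $J_M$, so $r\Phi$ is tame whenever $\Phi$ is.

\begin{lem}\label{ucp}
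There is a tame lift $\Phi:A\to\mc E_B$.
\end{lem}

\begin{proof}
Choose a sequence $(z_l)$ in $\{z\in A\odot\mc C:\|z\|_{\min}\leq1\}$ that is dense in this set for the projective tensor norm. By (N3) there are $\delta_l>0$ such that $\|b^*z_lb\|_{\max}\leq2$ for all contractions $b\in M$ with $\|b\|_2\leq\delta_l$. Here and below, maximal norms are taken in $M\otimes_{\max}\mc C$. Choose increasing finite-dimensional operator systems $F_k\subset A$, with dense union, such that $z_1,\dots,z_k\in F_k\odot\mc C$.

Fix $k$, a self-adjoint basis $x_1,\dots,x_n$ of $F_k$, and a small $\eta>0$. The algebra $M$ is a direct summand of $B^{**}$. By (T4) and convexity there is a contractive cp map $\Psi:F_k\to B$ with $\|\Psi(x_j)-x_j\|_2<\eta^2$ for all $j$. Let $p$ be the spectral projection of $\sum_j(\Psi(x_j)-x_j)^2$ for $[0,\eta^2]$. Then $\tau(1-p)\leq n\eta^2$ and $\|(\Psi(x_j)-x_j)p\|\leq\eta$. If $\eta$ is small enough, the elements $\Delta_l=\Psi(z_l)-z_l$ therefore satisfy
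\[\|\Delta_lp\|_{\max}\leq1,\qquad\|p\Delta_l\|_{\max}\leq1\qquad(l\leq k).\]

Now that $\Psi$ is fixed, we apply (N3) to $\Psi(z_l)\in B\odot\mc C$ as well as to $z_l$. Both have minimal norm at most $1$. By Kaplansky's theorem we can choose a contraction $c\in B$ such that $e=c-p$ satisfies $\|e\|_2\leq\eta$, with $\|e\|_2$ so small that $\|e^*\Delta_le\|_{\max}\leq16$ for $l\leq k$. Define a ucp map $\Phi_k:F_k\to B$ by
\[\Phi_k(x)=c^*\Psi(x)c+\tau(x)\big(1-c^*\Psi(1)c\big).\]
For small $\eta$ we have $\|\Phi_k(x)-x\|_2\leq\|x\|/k$ on $F_k$. Moreover
\[\Phi_k(z_l)=c^*z_lc+e^*\Delta_le+p\Delta_lc+e^*\Delta_lp+\big(1-c^*\Psi(1)c\big)\otimes(\tau\otimes\id)(z_l).\]
So if $l\leq k$ and $b\in M$ is a contraction with $\|b\|_2\leq\delta_l$, then
\[\|b^*\Phi_k(z_l)b\|_{\max}\leq2+16+1+2+1=22.\]

The maps $\Phi_k$ define a lift $\Phi:A\to\mc E_B$. Let $b\in J_M$ be a contraction. By (T3), $\|b^*\Phi(z_l)b\|_{\max}\leq22$ for every $l$. By density and (T1), $b^*\Phi(\cdot)b$ is nuclear.
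\end{proof}

\begin{lem}\label{sep}
Suppose we are given a separable subset of $\mc E_B$ and finitely many tame lifts of $A$ with values in $\mc E_B$. There is a separable unital $C^*$-algebra $E\subset\mc E_B$, containing the subset and the ranges of the lifts, such that $I=E\cap J_B$ and $D=q(E)$ satisfy the following.
\begin{enumerate}
\item[(a)] For every $x\in E_+\setminus I$, the algebra $\overline{xIx}$ is stable and full in $I$. In particular $I$ is stable.
\item[(b)] $K_1(D)=0$, and $\tau$ identifies $K_0(D)$ with a divisible subgroup of $\mb R$.
\item[(c)] The given lifts are weakly nuclear as maps into $\mc M(I)$.
\end{enumerate}
\end{lem}

\begin{proof}
We first prove the following comparison property.
\begin{equation}\label{comp}
\text{If }x\in(\mc E_B)_+\setminus J_B\text{ and }b\in(J_B)_+,\text{ then }\inf_{y\in J_B}\|y^*xy-b\|=0.
\end{equation}
Represent $x$ and $b$ by positive sequences, and let $0<\eta<\|q(x)\|$. For large $k$ the numbers $d_\tau((x_k-\eta)_+)$ are bounded away from $0$, whereas $d_\tau((b_k-\eta)_+)\to0$. Strict comparison gives $c_k\in B$ with
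\[\|c_k^*(x_k-\eta)_+c_k-(b_k-\eta)_+\|\to0.\]
Put $f(t)=((t-\eta)_+/t)^{1/2}$ and $y_k=f(x_k)c_k$. This sequence is bounded, since $f(t)^2\leq(t-\eta)_+/\eta$. It defines $y\in B_\infty$ with $y^*xy=(b-\eta)_+$. The elements $yb^{1/m}$ lie in $J_B$. Letting $m\to\infty$ and then $\eta\to0$ proves \eqref{comp}.

Next, by (N2) and (T3), $B_\infty\otimes_{\max}\mc C\to M_\infty\otimes_{\max}\mc C$ is isometric. So if $\Phi:A\to\mc E_B$ is tame and $b\in J_B$, then $b^*\Phi(\cdot)b$ is nuclear into $B_\infty$ by (T1). It is then nuclear into the ideal $J_B$.

We construct $E$ as the closure of an increasing sequence of separable subalgebras. At each stage we adjoin three countable sets.
\begin{itemize}
\item Witnesses to \eqref{comp} for the elements $(x-\eta)_+\notin J_B$ and $b$, where $\eta$ is rational and $x,b$ run through countable dense sets.
\item Preimages of elements of $M$ that witness $K_1(M)=0$, the injectivity of $\tau_*$ on $K_0(M)$, and divisibility, for the $K$-classes of the current stage.
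\item The images in $J_B$ of matrix units, under a sequence of factorizations approximating $b^*\Phi(\cdot)b$. Here $\Phi$ is a given lift and $b$ runs through a countable dense set.
\end{itemize}
Then (b) and (c) hold. Every $x\in E_+\setminus I$ Cuntz dominates one of the chosen cut-downs, so \eqref{comp} holds for $(E,I)$. In particular $\overline{xIx}$ is full in $I$.

For stability, let $a\in\overline{xIx}$ be positive, with $ea=a$ for a positive contraction $e\in\overline{xIx}$. The element $x'=(1-e)x(1-e)$ is orthogonal to $a$ and is not in $I$. Choose $y\in I$ with $y^*x'y$ close to $a$. Then $t=x'^{1/2}ye$ lies in $\overline{xIx}$, the element $t^*t$ is close to $a$, and $att^*=0$. By the Hjelmborg--R{\o}rdam criterion \cite{HR}, $\overline{xIx}$ is stable.
\end{proof}

\subsection{Existence and uniqueness of homomorphic lifts}

The next lemma allows us to cancel the summand $\sigma$ in (K2). The resulting uniqueness statement is an approximate form of Szab\'o's uniqueness theorem \cite{szabo}. We give a direct proof, since the same unitaries are needed for existence.

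\begin{lem}\label{shift}
Let $\varphi:A\to\mc L(H')$ and $\sigma:A\to\mc L(H)$ be representations on Hilbert $I$-modules. Suppose that $U(\varphi\oplus\sigma^\infty)U^*\equiv\varphi$ for a unitary $U:H'\oplus H^\infty\to H'$. Then there is a norm-continuous path of unitaries $W_t:H'\oplus H\to H'$, $t\geq1$, such that for every $\psi\equiv\varphi$,
\[W_t(\psi\oplus\sigma)W_t^*\equiv\psi\qquad\text{and}\qquad W_t(\psi(a)\oplus\sigma(a))W_t^*\to\psi(a)\quad(a\in A).\]
\end{lem}

\begin{proof}
Let $V_n:H^\infty\oplus H\to H^\infty$ insert the extra summand in position $n+1$. Then $V_{n+1}V_n^*$ transposes the positions $n+1$ and $n+2$. Join $V_n$ to $V_{n+1}$ by scalar unitary matrices acting in these two positions, and put $W_t=U(1\oplus V_t)(U^*\oplus1)$.

For $\varphi'=U(\varphi\oplus\sigma^\infty)U^*$ we have $W_t(\varphi'\oplus\sigma)W_t^*=\varphi'$ for all $t$. For compact $x$ we have $W_t(x\oplus0)W_t^*\to x$ in norm. Apply this to $x=\psi(a)-\varphi'(a)$.
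\end{proof}

In the following statement, $E$ denotes a separable unital subalgebra of $\mc E_B$ containing the ranges of the maps involved, and $I=E\cap J_B$. When $E$ is enlarged, $KK$-classes are pushed forward.

\begin{prop}\label{lifts}\hspace*{\fill}
\begin{enumerate}
\item[(i)] Let $\varphi,\psi:A\to E$ be tame homomorphic lifts with $[\varphi,\psi]=0$ in $KK(A,I)$. Then they are approximately unitarily equivalent by unitaries in $1+J_B$.
\item[(ii)] Let $\varphi_0:A\to E$ be a tame homomorphic lift, and let $\nu\in KK(A,I)$ satisfy $\nu_*[1]=0$. After enlarging $E$, there is a tame homomorphic lift $\varphi:A\to E$ with $[\varphi,\varphi_0]=\nu$.
\item[(iii)] Let $\kappa\in KK(A,B)$ preserve the class of the unit and the trace on $K_0$. For some $E\supset\iota(B)$ there is a tame homomorphic lift $\varphi:A\to E$ with $[\varphi]=[\iota]\circ\kappa$ in $KK(A,E)$.
\end{enumerate}
\end{prop}

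\begin{proof}
Let $\Phi$ be as in Lemma \ref{ucp}. Enlarge $E$ so that it contains $\iota(B)$ and satisfies Lemma \ref{sep} for $\Phi$ and the given lifts. The algebra $E$ is the pullback of $\mc M(I)$ and $D$ over the corona of $I$. So lifts $A\to E$ correspond to ucp maps $A\to\mc L(H)$ that are congruent to $\Phi$. We begin with four observations.

\emph{Absorption.} Let $\sigma$ be any weakly nuclear representation. Then $\Phi\oplus0$, acting on $H\oplus H$, is unitarily equivalent modulo compacts to $\Phi\oplus0\oplus\sigma$. Indeed, $\sigma$ is the sum of a unital representation and a zero representation. The first is absorbed by $\Phi$, by (K3) and Kasparov's stabilization theorem. The second is absorbed by the zero summand. Thus Lemma \ref{shift} applies to every representation congruent to $\Phi\oplus0$.

\emph{Uniqueness.} Let $\varphi,\psi\equiv\Phi\oplus0$ be weakly nuclear representations with $[\varphi,\psi]=0$. Take $\sigma$ and $u_n$ from (K1) and (K2), and $W_t$ from Lemma \ref{shift}. For large $n$ and $t$, the unitary $W_tu_nW_t^*\in1+\mc K(H\oplus H)$ approximately conjugates $\varphi$ to $\psi$. The same argument applies with $\mb C$ in place of $A$. It shows that a projection $p\equiv1\oplus0$ with $[p,1\oplus0]=0$ in $K_0(I)$ is conjugate to $1\oplus0$ by a unitary in $1+\mc K(H\oplus H)$.

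\emph{Changing the class.} Let $\varphi_0\equiv\Phi\oplus0$ be a weakly nuclear representation, and let $\nu\in KK(A,I)$. Write $\nu=[\rho,\sigma]$ with $\rho,\sigma$ weakly nuclear, and take $W_t$ for $\varphi_0$ and $\sigma$. Put $\varphi=W_1(\varphi_0\oplus\rho)W_1^*$. Then $\varphi\equiv\varphi_0$. The path $W_t(\varphi_0\oplus\sigma)W_t^*$, $t\in[1,\infty]$, ends at $\varphi_0$ and is constant modulo compacts. Hence $[\varphi,\varphi_0]=\nu$.

\emph{Tameness.} Every homomorphic lift $\varphi:A\to E$ that is weakly nuclear into $\mc M(I)$ is tame. To see this, let $(e_n)$ be an approximate unit of $I$ that is quasicentral in $E$. Then $\varphi$ is the point-norm limit of
\[e_n^{1/2}\varphi(\cdot)e_n^{1/2}+(1-e_n)^{1/2}\Phi(\cdot)(1-e_n)^{1/2}.\]
The first summand is nuclear. The second becomes nuclear after compression by any $b\in J_M$.

We now prove the three statements.

(i) Apply uniqueness to $\varphi\oplus0$ and $\psi\oplus0$. The resulting unitaries asymptotically commute with $1\oplus0$. The polar parts of their upper left corners are the required unitaries in $1+I$.

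(ii) Change the class of $\varphi_0\oplus0$ by $\nu$, to obtain a representation $\varphi'$. Then $[\varphi'(1),1\oplus0]=\nu_*[1]=0$. After conjugating by a unitary in $1+\mc K(H\oplus H)$, which does not affect the class, we have $\varphi'=\varphi\oplus0$ with $\varphi$ unital. This lift is tame by the last observation.

(iii) Let $\theta:A\to D$ be the inclusion, and put $\mu=[\iota]\circ\kappa\in KK(A,E)$. By the UCT and Lemma \ref{sep}(b), $KK(A,D)=\operatorname{Hom}(K_0(A),K_0(D))$. Since $\kappa$ preserves the trace, $q_*\mu=[\theta]$. So the boundary map sends $[\theta]$ to $0$ in $KK^1(A,I)$.

This boundary class is the class of the pullback of $E$ along $\theta$, and $\Phi$ is a weakly nuclear splitting of that extension. By (K1) and absorption, there is a weakly nuclear representation $\varphi_0\equiv\Phi\oplus0$. We regard it as a $*$-homomorphism into $M_2(E)$. By exactness, $\mu-[\varphi_0]$ is the image of some $\nu\in KK(A,I)$. Changing the class by $\nu$ gives $\varphi'$ with $[\varphi']=\mu$.

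The class $[\varphi'(1),1\oplus0]\in K_0(I)$ vanishes in $K_0(E)$, because $\kappa$ preserves the unit. Since $K_1(D)=0$, it vanishes in $K_0(I)$. We finish as in (ii).
\end{proof}

\subsection{Proof of the Main Theorem}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1: moving $A$ into $B$.} We use intertwining through reparametrizations, as in \cite{gabe}. By the UCT, $\alpha$ is induced by some $\kappa\in KK(A,B)$. Let $\varphi:A\to E$ be as in Proposition \ref{lifts}(iii).

Let $r,r':\mb N\to\mb N$ be strictly increasing. Their restrictions to $E$ agree modulo $J_B$, so they form a Cuntz pair with values in a larger separable subalgebra of $\mc E_B$. We compute
\[[r\varphi,r'\varphi]=[r,r']\circ[\varphi]=[r,r']\circ[\iota]\circ\kappa=[r\iota,r'\iota]\circ\kappa=0.\]
By Proposition \ref{lifts}(i), $r\varphi$ and $r'\varphi$ are approximately unitarily equivalent by unitaries in $1+J_B$.

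Choose a representing sequence $(\varphi_k(a))_k$ for each $\varphi(a)$. We claim that for every finite $F\subset A$ and $\eta>0$ there is $k_0$ with the following property. For all $k,l\geq k_0$ there is a unitary $w\in B$ such that
\[\|w-1\|_2<\eta\qquad\text{and}\qquad\|w\varphi_l(a)w^*-\varphi_k(a)\|<\eta\quad(a\in F).\]
Otherwise the exceptional pairs $(k,l)$ would yield $r$ and $r'$ contradicting the previous paragraph. Here we use that unitaries in $B_\infty$ lift to sequences of unitaries.

Apply the claim to increasing finite sets with dense union and to tolerances with sum less than $\eps/2$. We obtain indices $r(1)<r(2)<\cdots$ and unitaries $v_n=w_1\cdots w_{n-1}\in B$ with two properties.
\begin{itemize}
\item The sequence $(v_n)$ converges in $\|\cdot\|_2$ to a unitary $v\in M$ with $\|v-1\|_2<\eps/2$.
\item The sequence $v_n\varphi_{r(n)}(a)v_n^*$ converges in norm for a dense set of $a\in A$.
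\end{itemize}
Let $\tilde v\in\mc E_B$ be the class of $(v_n)$. Then $\Ad\tilde v\circ r\varphi=\iota f$ for a $*$-homomorphism $f:A\to B$. Applying $q$ shows that $f(a)=vav^*$. In $K_*(\mc E_B)$ we have $\iota_*f_*=r_*\iota_*\alpha=\iota_*\alpha$. Since $K_*(B)\to K_*(B_\infty)$ is injective, $f_*=\alpha$.

Replace $A$ by $vAv^*$, which is again admissible. We may now assume that $A\subset B$ and that the inclusion $f$ induces $\alpha$. By the UCT, $f$ is a $KK$-equivalence.

\emph{Step 2: an approximate inverse.} We apply Proposition \ref{lifts} with the roles of $A$ and $B$ exchanged. Part (iii), for $[f]^{-1}$, gives a tame homomorphic lift $\psi_0:B\to\mc E_A$. Its restriction to $A$ forms a Cuntz pair with $\iota|_A$. Put
\[\nu=-[\psi_0|_A,\iota|_A]\circ[f]^{-1}.\]
All the maps are unital, so $\nu_*[1]=0$. Part (ii) gives a tame homomorphic lift $\psi:B\to\mc E_A$ with $[\psi,\psi_0]=\nu$. Thus $[\psi|_A,\iota|_A]=0$, with coefficients in a separable subalgebra of $J_A$.

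Now regard $\psi$ as a map into $\mc E_B\supset\mc E_A$. Then $[\psi,\iota|_B]\circ[f]=0$, and so $[\psi,\iota|_B]=0$. We apply part (i) twice, once in $\mc E_A$ and once in $\mc E_B$. For finite sets $F\subset A$ and $F'\subset B$ and $\eta>0$, it gives unitaries $w\in1+J_A$ and $w'\in1+J_B$ such that
\[\|w\psi(a)w^*-\iota(a)\|<\eta\quad(a\in F),\qquad\|w'\psi(b)w'^*-\iota(b)\|<\eta\quad(b\in F\cup F').\]
Put $y=w'w^*\in1+J_B$. For $b\in F\cup F'$, the element $y^*\iota(b)y$ is within $\eta$ of $w\psi(b)w^*\in\mc E_A$. For $a\in F$, the element $y^*\iota(a)y$ is within $2\eta$ of $\iota(a)$.

\emph{Step 3: intertwining.} Taking late terms of representing sequences, we find unitaries $y_n\in B$ with
\[\|y_n-1\|_2\to0,\qquad\|y_na-ay_n\|\to0,\qquad\operatorname{dist}(y_n^*by_n,A)\to0\]
for all $a\in A$ and $b\in B$. Elliott's one-sided intertwining \cite[Proposition 2.3.5]{rordam} produces a subsequence such that $\Ad(y_{n_1}\cdots y_{n_m})|_A$ converges pointwise in norm to an isomorphism $A\to B$. This isomorphism is approximately unitarily equivalent to $f$, so it induces $\alpha$.

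We may assume from the start that $\sum_n\|y_n-1\|_2<\eps/2$. The products $y_{n_1}\cdots y_{n_m}$ then converge in $\|\cdot\|_2$ to a unitary $y\in M$ with $\|y-1\|_2<\eps/2$, and the isomorphism is $\Ad y$. The unitary $u=yv$ has the required properties for the original algebra $A$.
\end{proof}

\subsection{The nuclear case}

If $A$ is nuclear, then (N1)--(N3) are automatic, and $M$ is the hyperfinite $\mathrm{II}_1$ factor by Connes' theorem. Theorem \ref{main} then contains the known classification of unital simple separable nuclear $\mc Z$-stable UCT algebras with a unique trace; see \cite{CGSTW}. The von Neumann algebra does not appear in that invariant because it is always the same one.

\section{Consequences}\label{sec:cons}

\subsection{The isomorphism problem}

Here icc groups are understood to be infinite. Let $G$ be an icc hyperbolic group with the Haagerup property. Then $C^*_r(G)$ is nuclear at infinity by Theorem \ref{hyp}. It has a unique trace and strict comparison by \cite{AGKP,robert}. It satisfies the UCT by Tu's theorem \cite{tu}. So it is admissible in $L(G)$.

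\begin{cor}\label{groups}
Let $G$ and $G'$ be icc hyperbolic groups with the Haagerup property. Then $C^*_r(G)\cong C^*_r(G')$ if and only if
\[L(G)\cong L(G')\qquad\text{and}\qquad\Ell(C^*_r(G))\cong\Ell(C^*_r(G')).\]
More precisely, let $\Theta:L(G)\to L(G')$ be any isomorphism, and let $\alpha$ be any isomorphism of the Elliott invariants. There is a unitary $u\in L(G')$ such that $\Ad u\circ\Theta$ restricts to an isomorphism $C^*_r(G)\to C^*_r(G')$ inducing $\alpha$.
\end{cor}

\begin{proof}
An isomorphism of the $C^*$-algebras preserves the unique trace, which gives necessity. For the rest, apply Theorem \ref{main} to $\Theta(C^*_r(G))$ and $C^*_r(G')$ inside $L(G')$.
\end{proof}

If $L(G)$ and $L(G')$ are interpolated free group factors, the first condition is automatic by \cite{openai}. In that case the Elliott invariant alone decides the question.

\subsection{Graph products}

Let $\Gamma$ be a finite simplicial graph with at least three vertices, no induced square, and no vertex adjacent to all the others. A graph product of nontrivial finite groups over $\Gamma$ is hyperbolic \cite{meier} and has the Haagerup property \cite{CF}. It is non-elementary and has no nontrivial finite normal subgroup, so it is icc. Corollary \ref{groups} therefore applies to all of these groups. For the right-angled Coxeter group $W_\Gamma$ it takes an explicit form.

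\begin{cor}\label{racg}
Let $\Gamma$ and $\Lambda$ be graphs as above. Then $C^*_r(W_\Gamma)\cong C^*_r(W_\Lambda)$ if and only if $L(W_\Gamma)\cong L(W_\Lambda)$, the graphs have the same number of cliques, and their largest cliques have the same size.
\end{cor}

\begin{proof}
By Raum--Skalski \cite{RS}, $K_1(C^*_r(W_\Gamma))=0$, and $K_0$ is free abelian on the classes of the projections $\prod_{v\in C}\frac12(1+v)$. Here $C$ runs over the cliques, including the empty one. Let $c\geq4$ be the number of cliques and $\omega\geq1$ their largest size. Then $K_0\cong\mb Z^c$ and $\tau_*(K_0)=2^{-\omega}\mb Z$. So the Elliott invariant determines $c$ and $\omega$.

Conversely, write $K_0=\mb Ze\oplus\ker\tau_*$ with $\tau_*(e)=2^{-\omega}$. Then $[1]=2^\omega e+x$ with $x\in\ker\tau_*$. Since $[1]$ belongs to a basis of $K_0$, the vector $x$ is nonzero modulo $2$. Changing $e$ changes $x$ by an arbitrary element of $2^\omega\ker\tau_*$. The group $SL_{c-1}(\mb Z)$ acts transitively on the vectors of $(\mb Z/2^\omega)^{c-1}$ that are nonzero modulo $2$. So $c$ and $\omega$ determine the Elliott invariant, and Corollary \ref{groups} applies.
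\end{proof}

\subsection{Automorphisms}

Taking $G'=G$ in Corollary \ref{groups} gives the next result. For free groups we use the computation $K_0(C^*_r(\mb F_n))=\mb Z[1]$ and $K_1(C^*_r(\mb F_n))=\mb Z^n$ of \cite{PV}.

\begin{cor}\label{aut}
If $G$ is an icc hyperbolic group with the Haagerup property, the natural homomorphism
\[\operatorname{Aut}(C^*_r(G))\to\operatorname{Out}(L(G))\times\operatorname{Aut}(\Ell(C^*_r(G)))\]
is surjective. In particular, $\operatorname{Aut}(C^*_r(\mb F_n))$ maps onto $\operatorname{Out}(L(\mb F_n))\times GL_n(\mb Z)$ for $2\leq n<\infty$.
\end{cor}

Thus every automorphism of $L(\mb F_n)$ preserves $C^*_r(\mb F_n)$ after an inner correction. Also, every matrix in $GL_n(\mb Z)$ is induced on $K_1$ by a unitary of $L(\mb F_n)$ that normalizes $C^*_r(\mb F_n)$.

\subsection{Tempered representations}

A unitary representation is \emph{tempered} if it extends to the reduced $C^*$-algebra. The last corollary does not need the Haagerup property.

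\begin{cor}\label{tempered}
Let $G$ be a subgroup of a hyperbolic group. Then $C^*_r(G)^{**}=L(G)\oplus N$ with $N$ injective. Equivalently, every tempered representation of $G$ that is disjoint from the regular representation generates an injective von Neumann algebra.
\end{cor}

\begin{proof}
Put $A=C^*_r(G)$. Write $A^{**}=L(G)\oplus N$, and let $\pi:A\to N$ be the canonical map. By Kaplansky's theorem there is a net of contractions $b_i\in A$ converging $*$-strongly to $0\oplus1_N$. In particular $\|b_i\|_2\to0$. For $z\in A\odot\mc C$, (T2) and Theorem \ref{hyp} give
\[\|\pi(z)\|_{N\otimes_{\max}\mc C}\leq\liminf_i\|b_i^*zb_i\|_{A\otimes_{\max}\mc C}\leq\|z\|_{\min}.\]
So $\pi$ is nuclear by (T1).

Let $F\subset N$ be a finite-dimensional operator system. By (T4), the inclusion of $F$ in $N$ is a point-ultraweak limit of maps $\pi\circ\Psi$, with $\Psi:F\to A$ contractive and cp. These maps approximately factor through matrix algebras. By Arveson's extension theorem $N$ is semidiscrete, and hence injective.
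\end{proof}

For example, up to quasi-equivalence, the regular representation is the only non-injective factor representation of $C^*_r(\mb F_n)$ for $n\geq2$.

\begin{rmk}
Corollary \ref{tempered}, and with it Theorem \ref{hyp}, does not extend to all graph products. The group $\mb F_2\times\mb Z$ is the right-angled Artin group of a path with three vertices. Its representation on $\ell^2(\mb F_2)$ in which $\mb Z$ acts trivially is tempered and disjoint from the regular representation, and it generates $L(\mb F_2)$.
\end{rmk}

\end{document}
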